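\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\TT{\mathcal T}
\def\DD{\mathcal D}
\def\LL{\mathcal L}
\def\MM{\mathcal M}
\def\eps{\varepsilon}
\newcommand{\la}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[The Landau equation between two walls]{Global bounded solutions of the hard-sphere Landau equation between planes, cylinders and spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove pointwise bounds, with no smallness or hydrodynamic assumption, for the hard-sphere Landau equation between two parallel planes, coaxial cylinders or concentric spheres, for solutions with the symmetry of the domain. Each wall may combine prescribed inflow, diffuse reflection and partial specular reflection, at any temperature and any compatible tangential velocity. It follows that bounded solutions exist for all time, for arbitrary bounded and rapidly decaying data, which may contain vacuum. The key step is that the total number of collisions is finite. It rests on a scale-invariant interaction functional and a critical Hardy inequality on the collision spheres.
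\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
This paper concerns the Landau equation $\partial_tf+v\cdot\nabla_xf=Q(f,f)$ with the hard-sphere kernel,
\[
Q(G,f)=\dv_v\int_{\R^3}a(v-w)\big(G(w)\nabla f(v)-f(v)\nabla G(w)\big)\,dw,\qquad a(z)=|z|\big(|z|^2I-z\otimes z\big).
\]
The gas fills the region $\{r_0<r<r_1\}\subset\R^3$, where $0<r_0<r_1$ and $r$ is one of $x_1$, $|(x_1,x_2)|$, $|x|$. We label these cases $n=0,1,2$, and consider solutions with the planar, cylindrical or spherical symmetry of the region. In a moving orthonormal frame with first vector $\nabla r$, such a solution is a function $f(t,r,v)$, $v\in\R^3$, satisfying
\begin{equation}\label{L}
\TT f:=\partial_tf+v_1\partial_rf+r^{-1}Z(v)\cdot\nabla_vf=Q(f,f).
\end{equation}
For $n=0,1,2$ the field $Z$ is, respectively,
\[
0,\qquad (v_2^2,-v_1v_2,0),\qquad (v_2^2+v_3^2,-v_1v_2,-v_1v_3).
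\]
When $n=2$, the solution and all data are invariant under rotations of $v$ about the first axis.

At the wall $r=r_j$, a velocity is outgoing if $(2j-1)v_1>0$ and incoming if $(2j-1)v_1<0$. For incoming $v$ we impose
\begin{equation}\label{BC}
f=\alpha_jf(t,r_j,-v_1,v_2,v_3)+(1-\alpha_j)\big(\theta_j\MM_j(v)J_j(t)+(1-\theta_j)\,g(t,r_j,v)\big).
\end{equation}
Here $\alpha_j\in[0,1)$, $\theta_j\in[0,1]$, and $J_j=\int_{\rm out}f|v_1|\,dv$ is the outgoing mass flux. The Maxwellian $\MM_j$ has an arbitrary positive temperature and an arbitrary tangential mean velocity (zero if $n=2$), and $\int_{\rm in}\MM_j|v_1|\,dv=1$. The choice $\alpha_j=\theta_j=0$ is the inflow condition, and $\theta_j=1$ is Maxwell's condition. With $\la v=(1+|v|^2)^{1/2}$, the initial and inflow data are measurable and satisfy
\begin{equation}\label{data}
f_0,\,g\ge0,\qquad \mathcal K_k:=\|\la v^kf_0\|_{L^\infty}+\|\la v^kg\|_{L^\infty}<\infty\quad\text{for every }k.
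\end{equation}

We call a solution $f\ge0$ in the sense of distributions on $(0,T)$ \emph{regular} if $\la v^kf\in L^\infty$ and $\la v^k\nabla_vf\in L^2$ for every $k$, and its traces satisfy \eqref{BC} and $f(0)=f_0$. These conditions are only qualitative. They are met by classical solutions that decay rapidly together with their velocity gradients.

\subsection{Main results}
The first theorem says that no pointwise blow-up occurs, whatever the size of the data and however far the walls are from a common equilibrium.

\begin{theorem}[Unconditional pointwise bounds]\label{thm:bound}
Assume \eqref{data}, and let $T>0$ and $k\ge13$. There is a constant $C$, depending only on $T,k,\mathcal K_k,r_0,r_1$ and the wall parameters, such that every regular solution of \eqref{L}--\eqref{BC} on $(0,T')$, $T'\le T$, satisfies
\[
f(t,r,v)\le C\la v^{-k}.
\]
\end{theorem}

The estimate is stable under a viscous approximation, and so it produces solutions.

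\begin{theorem}[Global existence]\label{thm:exist}
For all data satisfying \eqref{data}, the problem \eqref{L}--\eqref{BC} has a solution $f\ge0$ on $(0,\infty)$ in the sense of distributions, with $f(0)=f_0$, that obeys the bounds of Theorem~\ref{thm:bound} for all $T$ and $k$.
\end{theorem}

Neither a renormalization nor a defect measure is involved; the weak formulation is \eqref{weak} below. Away from vacuum we obtain all the macroscopic bounds on which the conditional regularity theory is built.

\begin{corollary}[Two-sided hydrodynamic bounds]\label{cor}
Assume in addition that $\theta_0,\theta_1<1$, and that $f_0$ and $g$ are bounded below by a positive constant for $|v|\le1$. Then the solution in Theorem~\ref{thm:exist} can be taken to be regular, and for every $T$ there is $C>0$ such that on $(0,T)\times(r_0,r_1)$,
\[
\int f\,dv\ge C^{-1},\qquad \int f\big(\la v^2+|\log f|\big)\,dv\le C,\qquad C^{-1}I\le a*f\le C\la v^3I .
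\]
\end{corollary}

\subsection{Background and comments}
\subsubsection{Conditional regularity and boundaries}
If the mass, energy and entropy densities are under control, the Landau equation can be treated as a linear kinetic Fokker--Planck equation. Interior regularity is obtained this way in \cite{GIMV,HS,Sne}, and H\"older continuity up to the boundary in \cite{Sil,Zhu1}. Zhu \cite{Zhu2} showed that the kinetic H\"older exponent $1/2$ is attained, and is optimal, under inflow conditions, and noted the consequence for the Landau equation. Kim and Weidner \cite{KW1,KW2} treat diffuse and Maxwell walls. To apply any of these results to a large solution, one must know beforehand that the solution and its coefficients are bounded. That input is the subject of this paper.

\subsubsection{Large data}
The space-homogeneous equation is globally regular \cite{DV,GS}. In the inhomogeneous case, general data give renormalized solutions with a defect measure \cite{Vil}. The global theory in domains is perturbative; see \cite{GHJO,OW,KS}. Kernels of size $|z|^{\gamma+2}$ with $\gamma\in(\sqrt3,2]$ allow implosions in three dimensions \cite{B+}, and obstructions to blow-up are studied in \cite{GHS}. Our kernel has $\gamma=1$. We know of no earlier construction of global bounded solutions, for arbitrary data, of a boundary value problem for the Landau equation.

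\subsubsection{Interaction functionals}
Functionals that count crossings of particles on a line go back to Bony \cite{Bony}. They were applied to the Boltzmann equation with truncated kernels in \cite{Cer,BCP}, and to the BGK equation in a slab in \cite{CS}. The closest earlier result is due to Zhu \cite{Zhu3}. He proves unconditional pointwise bounds for the hard-sphere \emph{Boltzmann} equation on a periodic interval, using a functional that measures the normal relative speed together with a comparison of gain and loss terms. The Landau operator has no gain--loss splitting. It also differentiates the weight in the functional, and the natural weight is singular.

\subsubsection{Outline of the proof}
In the plane case the equation is invariant under $f\mapsto\lambda f(\lambda t,\lambda r,v)$ and under $f\mapsto\lambda^4f(t,\lambda r,\lambda v)$. Both preserve the mass per unit area. The problem is therefore critical, and the only additional information comes from the entropy.

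We use the weight $\sgn(r-s)\,z_1/|z|$ for two particles at $r$ and $s$ with relative velocity $z$. Its velocity gradient is of size $|z|^{-1}$, while collisions diffuse only along two-dimensional spheres, on which Hardy's inequality fails. Averaging over the second particle repairs the failure, at the price of exactly one factor of the entropy (Lemma~\ref{hardy}). This gives $\int ff_*|z|<\infty$ over any bounded time interval, and hence uniform integrability of $f\log f$. The same functional then bounds a high power of $f$ by the first power of its supremum. A De Giorgi iteration that needs no lower bound on the density finishes the proof. The boundary weight in Lemma~\ref{weight} is a variant of those of Carrapatoso and Mischler \cite{CM}, and truncated entropies were used for the Landau equation in \cite{GGIV}.

\subsubsection{What remains open}
We do not treat solutions without symmetry, regions containing the centre, or other kernels. For $\gamma<1$, and so for the Coulomb kernel, the mass is supercritical under the second scaling and our method does not apply. Uniqueness and higher regularity are not proved here. In the setting of Corollary~\ref{cor} the equation is locally uniformly elliptic in $v$, so that the local H\"older estimates of \cite{GIMV}, and those of \cite{Sil,Zhu1} for H\"older inflow data, apply to it.

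\subsection{Organization of the paper}
Section~\ref{s2} collects the tools. The integral estimates are in Section~\ref{s3}, and Theorem~\ref{thm:bound} is proved in Section~\ref{s4}. Section~\ref{s5} contains the proofs of Theorem~\ref{thm:exist} and Corollary~\ref{cor}. The Hardy inequality is proved in the appendix.

\section{Preliminaries}\label{s2}
All estimates are carried out for regular solutions of
\begin{equation}\label{Leps}
\TT f=Q(f,f)+\eps\Delta_vf,\qquad 0\le\eps\le1,
\end{equation}
with the boundary condition \eqref{BC}.

\subsection{Notation}
\begin{itemize}[leftmargin=*]
\item We write $f_*=f(t,r,w)$, $z=v-w$, $\zeta=z_1^2/|z|^2$ and $\Lambda=(1+|v|^2+|w|^2)^{1/2}$. Gradients are in velocity, and $|\xi|_a^2=a\xi\cdot\xi$.
\item The symbols $\iint$ and $\iiint$ denote integration against $r^ndr\,dv$ and $r^ndr\,dv\,dw$. The operator $\TT$ is skew with respect to $dt\,r^ndr\,dv$. Moreover $Z\cdot v=0$, and $\TT(rv_1)=v_1^2+Z_1\ge|Z|$.
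\item The symbols $\int_+$ and $\int_-$ denote integration over outgoing and incoming velocities against $r_j^n|v_1|\,dv$, summed over both walls. We set $\int_\Sigma=\int_++\int_-$ and $J=J_0+J_1$. The affine function $\ell(r)$ equals $2j-1$ at $r_j$.
\item We put $b=\dv a=-2|z|z$, and $\bar a=a*f$, $\bar b=b*f$, $\bar c=-\dv\bar b=8|\cdot|*f$, $A=\bar a+\eps I$. Thus
\[
Q(f,h)=\dv(\bar a\nabla h-\bar bh)=\bar a:D^2h+\bar ch .
\]
\item The following are functions of time:
\[
m_l=\iint f\la v^l,\quad \Gamma_l=\int_\Sigma f\la v^l,\quad N=\iiint ff_*|z|,\quad N_l=\iiint ff_*|z|^3\Lambda^{l-2}.
\]
\item In Sections~\ref{s3} and \ref{s4}, implicit constants depend only on $T,\mathcal K_{13},r_0,r_1$ and the wall parameters, unless we say otherwise.
\end{itemize}

\subsection{Green's formula and collision identities}
We use the standard trace theory for kinetic Fokker--Planck equations \cite{Car,Mis,Zhu1} in the following form. Suppose that, on bounded sets of velocities, $f$ is bounded, $\nabla f\in L^2$ and $\TT f\in L^2_{t,r}H^{-1}_v$. Then $f$ is continuous in time with values in $L^1_{\rm loc}$, and it has traces on the walls that inherit its pointwise bounds. The chain rule holds for $h=\beta(f)$ with $\beta\in W^{2,\infty}_{\rm loc}$, and so does Green's formula
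\begin{equation}\label{green}
\frac d{dt}\iint h\phi+\int_+h\phi-\int_-h\phi=\iint h\,\TT\phi+\iint(\TT h)\,\phi .
\end{equation}
For regular solutions, $\phi$ may grow polynomially, and
\begin{equation}\label{chain}
\TT\beta(f)=\dv\big(A\nabla\beta(f)-\bar b\beta(f)\big)-\beta''(f)|\nabla f|_A^2+\bar c\big(f\beta'(f)-\beta(f)\big).
\end{equation}
The convex functions $s\log s$ and $s\log_+(s/\kappa)$ are reached by approximation.

We have $\iint Q(f,h)\phi=\iiint hf_*\LL\phi$, where $\LL\phi=a(z):D^2\phi(v)+2b(z)\cdot\nabla\phi(v)$. For $k\ge2$,
\begin{equation}\label{pov}
\begin{aligned}
\LL\la v^k&=k|z|\la v^{k-2}\big(2|w|^2-2|v|^2+(k-2)\la v^{-2}|v\wedge w|^2\big)\\
&\le k|z|\la v^{k-2}\big(k\la w^2-2\la v^2\big).
\end{aligned}
\end{equation}
The entropy dissipation is
\begin{equation}\label{D}
\DD=\frac12\iiint\frac{|(\nabla_v-\nabla_w)(ff_*)|_a^2}{ff_*}=4\iint|\nabla\sqrt f|_{\bar a}^2-8N .
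\end{equation}
Symmetrization in $v,w$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{CS}
\Big|\iint Q(f,f)\phi\Big|\le\DD^{1/2}\Big(\iiint ff_*|\nabla\phi(v)-\nabla\phi(w)|_a^2\Big)^{1/2}.
\end{equation}
We say that $\phi$ has \emph{order} $l\ge2$ if $|D_v^i\phi|\lesssim\la v^{l-i}$ for $i\le2$. In that case $|\nabla\phi(v)-\nabla\phi(w)|\lesssim|z|\Lambda^{l-2}$, and the symmetrization of $\LL\phi$ is $O(|z|^3\Lambda^{l-2})$. Hence
\begin{equation}\label{order}
\Big|\iint(\TT f)\phi\Big|\lesssim m_l+\min\big\{N_l,(\DD N_{2l})^{1/2}\big\}.
\end{equation}

\subsection{A weight that makes the walls dissipative}
\begin{lemma}\label{weight}
For each $k\ge8$ there are $\psi\in C_c^\infty(\R^3)$ and $\bar\alpha<1$ such that $\omega_k=\la v^ke^{\ell(r)\psi(v)}$ has the following property. If $f\ge0$ satisfies \eqref{BC} with ``$\le$'', and $\Phi\ge0$ is convex with $\Phi(0)=0$, then
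\[
\int_-\Phi(\omega_kf)\le\bar\alpha\int_+\Phi(\omega_kf)+\int_-\Phi(\omega_kg).
\]
\end{lemma}
\begin{proof}
Take $\psi=\sgn(v_1)\tilde\psi$, where $\tilde\psi\ge0$ is smooth, even in $v_1$, symmetric about the first axis, and compactly supported in $\{v_1\ne0\}$. On a wall, $\omega_k=\la v^ke^{\pm\tilde\psi}$, with the plus sign for outgoing velocities. For $v$ incoming and $w$ outgoing, let $P(v,w)=\omega_k(v)\MM_j(v)/\omega_k(w)$. Letting $\tilde\psi$ increase to infinity on $\{v_1\neq0\}$ and using dominated convergence, we can arrange that
\[
\int_{\rm out}P(v,w)|w_1|\,dw\le1,\qquad \int_{\rm in}P(v,w)|v_1|\,dv\le\tfrac12 .
\]
The function $u=\omega_kf$ satisfies
\[
u(v)\le\alpha_ju(-v_1,v_2,v_3)+(1-\alpha_j)\Big(\theta_j\int_{\rm out}P(v,w)u(w)|w_1|\,dw+(1-\theta_j)\omega_kg\Big).
\]
Jensen's inequality gives the claim, with $\bar\alpha=(1+\max_j\alpha_j)/2$.
\end{proof}
We abbreviate $\omega=\omega_8$. Note that $\omega_k\approx\la v^k$, that $\TT\log\omega_k$ is bounded, and that $|D_v^i\log\omega_k|\lesssim\la v^{-i}$ for $i=1,2$.

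\subsection{The interaction inequality}
Let $\varrho\in(0,\infty]$ and $\chi(\sigma)=\sgn(\sigma)(1-|\sigma|/\varrho)_+$. Let $\Psi(\sigma,v,w)$ be smooth, with derivatives of polynomial growth, and assume $z_1\Psi(0,v,w)\ge0$. Set $\Xi=\chi(r-s)\Psi(r-s,v,w)$. Given two densities $h$ and $h'$, define
\begin{gather*}
\phi(t,r,v)=\int h'(t,s,w)\,\Xi\,s^nds\,dw,\qquad \phi'(t,s,w)=\int h(t,r,v)\,\Xi\,r^ndr\,dv,\\
\mathcal E(t)=\int_{r\ne s}h(t,r,v)\,h'(t,s,w)\,\big|(\TT_{r,v}+\TT_{s,w})\Xi\big|\,r^ns^n\,dr\,dv\,ds\,dw .
\end{gather*}

\begin{lemma}\label{bony}
Let $h,h'\ge0$ be bounded, decay rapidly, and satisfy \eqref{green}. On every time interval $I$,
\begin{align*}
\int_I\iiint hh'_*\,z_1\Psi(0,v,w)\lesssim{}&\sup_I\Big|\iint h\phi\Big|+\int_I\Big(\mathcal E+\int_\Sigma h|\phi|+\int_\Sigma h'|\phi'|\Big)\\
&+\int_I\Big(\Big|\iint(\TT h)\phi\Big|+\Big|\iint(\TT h')\phi'\Big|\Big).
\end{align*}
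\end{lemma}
\begin{proof}
Differentiate $\iint h\phi$ in time, using \eqref{green} in each of the two sets of variables. The jump of $\chi$ contributes $2z_1\Psi\,\delta_{r=s}$ to $(\TT_{r,v}+\TT_{s,w})\Xi$, and $r^n\approx1$. To justify the computation, mollify $\chi$ and use the continuity of translations in $L^2$.
\end{proof}

The singular weight that we need is
\[
\Psi_\delta(\sigma,z)=\frac{z_1\,\xi(z)}{(\delta^2+\sigma^2+|z|^2)^{1/2}},\qquad \xi\in C_c^\infty(B_{3/2}),\quad 1_{B_1}\le\xi\le1,\quad 0<\delta\le1/e.
\]
It satisfies $|\Psi_\delta|\le1$ and $|D_z^2\Psi_\delta|\lesssim\delta^{-2}$, as well as
\begin{equation}\label{psi1}
|\partial_\sigma\Psi_\delta|+|\nabla_z\Psi_\delta|\lesssim\frac{1_{|z|\le3/2}}{\delta+|\sigma|+|z|},\qquad z_1\Psi_\delta(0,z)\gtrsim|z|\zeta\,1_{\delta\le|z|\le1}.
\end{equation}
The term $\sigma^2$ is there to absorb the curvature. Indeed, $|Z(v)/r-Z(w)/s|\lesssim\la w^2(|z|+|r-s|)$ for $|z|\le3/2$, and therefore, uniformly in $\delta$,
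\begin{equation}\label{psi2}
|(\TT_{r,v}+\TT_{s,w})\Psi_\delta(r-s,z)|\lesssim\la w^2 .
\end{equation}

\subsection{Two inequalities on spheres}
Lemma~\ref{bony} only sees collisions for which $\zeta$ is not small. The next inequality recovers the others.

\begin{lemma}\label{angle}
For $H=H(z)\ge0$ and any sphere $S$ centred at the origin,
\[
\int_SH|z|\le3\int_SH|z|\zeta+\int_S(|z|\zeta)^{1/2}|\nabla H|_a .
\]
\end{lemma}
\begin{proof}
The matrix $a$ is $|z|^3$ times the projection onto the tangent plane. One has $\dv(a\nabla\zeta)=|z|(2-6\zeta)$ and $|\nabla\zeta|_a^2\le4|z|\zeta$. Multiply the first identity by $H/2$ and integrate by parts on $S$.
\end{proof}

For a measure $\nu\ge0$ on $\R^3$ and a $1$-Lipschitz function $\lambda\ge1$, define
\[
U_\nu(v)=\int_{|v-y|\le2}\frac{d\nu(y)}{|v-y|},\qquad [\nu]_\lambda=\sup_v\int\log_+\frac{4\lambda(v)}{|v-y|}\,d\nu(y).
\]

\begin{lemma}[Critical Hardy inequality]\label{hardy}
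There is an absolute constant $C$ such that, for any $f\ge0$ on $\R^3$, with $\bar a=a*f$, and any function $u$,
\[
\int(\tr\bar a)\,U_\nu^2u^2\,dv\le C[\nu]_\lambda^2\int\Big(|\nabla u|_{\bar a}^2+u^2\int f_*\big(|z|+\lambda(v)^{-2}|z|^3\big)\,dw\Big)dv .
\]
\end{lemma}
The proof is in Appendix~\ref{app}. Take $\lambda=1$ and $u=\sqrt f$, and combine with \eqref{D} and \eqref{CS}. We find that if $|\nabla\phi|\le U_\nu$, where $\nu$ is independent of $r$, then
\begin{equation}\label{sing}
\Big|\iint Q(f,f)\phi\Big|\lesssim[\nu]_1\,\DD^{1/2}(\DD+N+N_2)^{1/2}.
\end{equation}

\section{Integral estimates}\label{s3}
In this section and the next, $f$ is a regular solution of \eqref{Leps} and \eqref{BC} on $(0,T')$, $T'\le T$, such that
\begin{equation}\label{stand}
\omega f\le\bar M,\qquad \bar M\ge e,\qquad \eps\le\bar M^{-2}.
\end{equation}
This is no restriction when $\eps=0$. \emph{No constant will depend on $\bar M$ or $\eps$.} Time integrals and suprema with no stated range are over $(0,T')$.

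\subsection{Mass, energy and entropy}
For each $l\le8$, the boundary condition gives
\begin{equation}\label{flux}
\int_+f\la v^l-\int_-f\la v^l\ge c\,\Gamma_l-C(1+J),
\end{equation}
with $c>0$ because $\alpha_j<1$. Next, let $\beta(s)$ be either $s\log s$, or $s\log_+(s/\kappa)$ with $\kappa\ge\sup g$. Then
\begin{equation}\label{DG}
\int_-\beta(f)-\int_+\beta(f)\lesssim1+\Gamma_2 .
\end{equation}
To see this, we may by convexity treat the three terms of \eqref{BC} separately. The specular term contributes zero. For the inflow term, use $-\beta(f)\le f\la v^2+e^{-\la v^2}$. For the diffuse term, Jensen's inequality gives the Darroz\`es--Guiraud bound
\[
\int_{\rm in}\beta(\MM_jJ_j)|v_1|\le\beta(J_j)+CJ_j,\qquad
\beta(J_j)\le\int_{\rm out}\MM_j\beta(f/\MM_j)|v_1|\le\int_{\rm out}\big(\beta(f)+Cf\la v^2\big)|v_1| .
\]

\begin{lemma}\label{basic}
We have $\displaystyle\sup\iint f\big(\la v^2+|\log f|\big)+\int(\DD+\Gamma_2)\,dt\lesssim1$.
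\end{lemma}
\begin{proof}
The net mass outflow at the wall $r_j$ is $r_j^n(1-\alpha_j)(1-\theta_j)\big(J_j-\int_{\rm in}g|v_1|\big)$. So $m_0\lesssim1$, and $\int J_j\,dt\lesssim1$ if $\theta_j=0$. Now test with $\ell(r)v_1$. The collision and viscous terms vanish, and the boundary term is $\sum_jr_j^n\int fv_1^2\,dv\gtrsim\sum_j\theta_jJ_j$. In all cases, therefore,
\[
\int_0^tJ\lesssim1+\sup_{(0,t)}m_2^{1/2}+\int_0^tm_2 .
\]
The energy balance and \eqref{flux} give $m_2(t)+\int_0^t\Gamma_2\lesssim1+\int_0^tJ$. By Gr\"onwall's lemma, $m_2$ and $\int\Gamma_2\,dt$ are bounded. Finally, take $\beta(s)=s\log s$ in \eqref{chain}, and use \eqref{D}, \eqref{DG} and $-f\log f\le f\la v^2+e^{-\la v^2}$.
\end{proof}

\subsection{Higher moments}
\begin{proposition}\label{moments}
We have $\displaystyle\sup m_8+\int(\Gamma_8+N_8)\,dt\lesssim1$.
\end{proposition}
\begin{proof}
Let $I=[t_0,t_1]$ with $|I|\le1$, and put
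\[
d=\int_I\DD,\qquad Y=\sup_Im_8+\int_I(\Gamma_8+N_8),\qquad B_l=\int_I\iiint ff_*\,z_1^2\Lambda^{-1}\la v^l\la w^l .
\]

\emph{Step 1: the interaction terms.} For $l\in\{4,8\}$ we claim that
\[
B_l\lesssim P_l^2,\qquad P_l:=\sup_Im_l+\int_I\Big(\Gamma_l+\min\{N_l,(\DD N_{2l})^{1/2}\}\Big).
\]
Testing with $rv_1\la v^{l-1}$ and using \eqref{order} gives $\int_I\iint f|Z|\la v^{l-1}\lesssim P_l$. Apply Lemma~\ref{bony} with $h=h'=f$, $\varrho=\infty$ and $\Psi=z_1\Lambda^{-1}\la v^l\la w^l$. The functions $\phi$ and $\phi'$ are $m_l$ times functions of order $l$, and $\mathcal E\lesssim m_l\iint f|Z|\la v^{l-1}$. The claim follows from \eqref{order}. Interpolating $m_4$ and $\Gamma_4$ between the indices $2$ and $8$, we obtain
\begin{equation}\label{B48}
B_4\lesssim Y^{2/3}+dY,\qquad B_8\lesssim Y^2 .
\end{equation}

\emph{Step 2: the moment balance.} Let $\mathsf G$ be the sum of $\LL\la v^8$ and its image under $v\leftrightarrow w$. We always have $\mathsf G\lesssim|z|^3\Lambda^6$. If $\la w\le\la v/4$, then \eqref{pov} gives $\mathsf G\le-8|z|\la v^8$, and symmetrically. Hence
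\[
\mathsf G\le-c|z|^3\Lambda^6+C|z|W,\qquad W:=|z|^2\Lambda^{-2}\la v^4\la w^4 .
\]
Together with \eqref{flux} and Lemma~\ref{basic}, this yields
\begin{equation}\label{Y8}
Y\lesssim1+m_8(t_0)+|I|Y+\int_I\iiint ff_*|z|W .
\end{equation}

\emph{Step 3: the remaining term.} Apply Lemma~\ref{angle} to $H=ff_*W$, with $v+w$ fixed. Both $|z|$ and $\Lambda$ are constant on the spheres. So, with $\mathsf m=\min\{\la v,\la w\}$,
\[
(|z|\zeta)^{1/2}|\nabla_zW|_a\lesssim|z|^3|z_1|\Lambda^2\mathsf m^3\lesssim\big(|z|^3\Lambda^6\big)^{1/2}\big(z_1^2\Lambda^{-1}\la v^4\la w^4\big)^{1/2}.
\]
We also have $W|z|\zeta\lesssim z_1^2\Lambda^{-1}\la v^4\la w^4$ and $W^2|z|\zeta\lesssim z_1^2\Lambda^{-1}\la v^8\la w^8$. By the Cauchy--Schwarz inequality and \eqref{D},
\[
\int_I\iiint ff_*|z|W\lesssim B_4+(YB_4)^{1/2}+(dB_8)^{1/2}.
\]
Inserting this and \eqref{B48} into \eqref{Y8} gives $Y\lesssim1+m_8(t_0)+Y^{5/6}+(d+\sqrt d+|I|)Y$. Since $Y$ is finite, $Y\lesssim1+m_8(t_0)$ whenever $d+|I|$ is small. By Lemma~\ref{basic}, a bounded number of such intervals covers $(0,T')$.
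\end{proof}

\subsection{The number of collisions}
\begin{proposition}\label{finite}
We have $\int N\,dt\lesssim1$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{bony} with $h=h'=f$, $\varrho=\infty$ and $\Psi=\Psi_\delta$, where $\delta=1/\bar M$. Then $|\phi|+|\phi'|\lesssim1$, and $\mathcal E\lesssim1$ by \eqref{psi2}. The viscous terms are $O(\eps\delta^{-2})=O(1)$. By \eqref{psi1}, $|\nabla\phi|+|\nabla\phi'|\lesssim U_\nu$, where $\nu$ is the velocity marginal of $f(t)$. Young's inequality
\begin{equation}\label{young}
f\tau\le f\log_+(f/\kappa)+\kappa e^\tau\qquad(\tau\ge0,\ \kappa>0),
\end{equation}
with $\kappa=1$ and $\tau=\log(4/|z|)$ on $\{|z|<4\}$, shows that $[\nu]_1\lesssim1$. So \eqref{sing}, Lemma~\ref{basic} and Proposition~\ref{moments} give
\[
B:=\int\iiint ff_*|z|\zeta\,1_{\delta\le|z|\le1}\,dt\lesssim1+\Big(\int N\,dt\Big)^{1/2}.
\]
Apply Lemma~\ref{angle} to $H=ff_*$, with $v+w$ fixed. It shows that the region $\delta\le|z|\le1$ contributes $O(B+B^{1/2})$ to $\int N\,dt$. The region $|z|<\delta$ contributes $O(\bar M\delta^4)$, and the region $|z|>1$ at most $\int N_2\,dt$. Thus $\int N\,dt\lesssim1+(\int N\,dt)^{1/2}$, and the left side is finite.
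\end{proof}

\subsection{Non-concentration}
We have shown that the atomless measure
\[
\mu(I):=\int_I\big(1+\DD+N+N_8+\Gamma_8\big)\,dt
\]
has bounded total mass. From now on, $I_0=[t_0,t_1]$ is a time interval and $M_0\ge1$ is an upper bound for $\omega f(t_0)$ and $\omega g$. For $\varrho>0$, let $\nu_{t,r}$ be the measure on $\R^3$ with density $\int_{|s-r|<\varrho}f(t,s,w)\,s^nds$.

\begin{lemma}\label{small}
For every $\eta>0$ there is $\eta'>0$, independent of $M_0$, with the following property. If $\mu(I_0)\le\eta'$, then for some $\varrho=\varrho(\eta,M_0)\in(0,1)$,
\[
\int\la w^6\,d\nu_{t,r}+[\nu_{t,r}]_{\la\cdot}\le\eta\qquad\text{for all }t\in I_0\text{ and all }r.
\]
\end{lemma}
\begin{proof}
Choose $\kappa\approx M_0$ that bounds $f(t_0)$ and $g$, and let $\beta(s)=s\log_+(s/\kappa)$. Since $s\beta'(s)-\beta(s)\le s$, it follows from \eqref{chain} and \eqref{DG} that $\iint\beta(f)\lesssim\mu(I_0)$ on $I_0$. We have $\log_+(4\la v/|z|)\le\log_+(1/|z|)+C\la w$. Hence, by \eqref{young},
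\[
[\nu_{t,r}]_{\la\cdot}\lesssim\mu(I_0)+\kappa\varrho+\int\la w\,d\nu_{t,r}.
\]
By the bounds on the entropy and on $m_8$, the integral $\int\la w^6d\nu_{t,r}$ tends to zero with $\varrho$, at a rate that depends only on those bounds.
\end{proof}

\section{Pointwise bounds}\label{s4}
In this section we fix $p=60$ and set
\[
M=\max\Big\{e,\ \sup_{I_0}\|\omega f\|_{L^\infty}\Big\}\le\bar M,\qquad \delta=1/M,
\]
so that $\eps\delta^{-2}\le1$.

\subsection{A high power of the solution}
\begin{proposition}\label{Lp}
There is $\eta_0>0$, independent of $M_0$, such that $\mu(I_0)\le\eta_0$ implies
\[
\sup_{I_0}\iint(\omega f)^p\le C(M_0)\,M .
\]
\end{proposition}
\begin{proof}
Let $h=(\omega f)^p$, and define
\[
\mathfrak n=\int f_*\big(|z|+\la v^{-2}|z|^3\big)\,dw,\qquad \Pi=\iint\Big(\omega^p|\nabla f^{p/2}|_A^2+(1+\mathfrak n)h\Big).
\]
Then $\la v^{-2}\tr A\lesssim1+\mathfrak n$ and $|\bar b|^2\lesssim\bar c\tr\bar a$. Consequently $\iint|\nabla\sqrt h|_A^2\lesssim\Pi$. By \eqref{chain},
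\begin{equation}\label{Th}
\TT h=\omega^p\dv(A\nabla f^p-\bar bf^p)-\tfrac{4(p-1)}p\,\omega^p|\nabla f^{p/2}|_A^2+\big((p-1)\bar c+p\,\TT\log\omega\big)h .
\end{equation}
One integration by parts gives, for any $\phi$,
\begin{equation}\label{cost}
\Big|\iint(\TT h)\phi\Big|\lesssim\|\phi\|_{L^\infty}\Pi+\Pi^{1/2}\Big(\iint h\,(\tr A)\,|\nabla\phi|^2\Big)^{1/2}.
\end{equation}
Let $\eta\in(0,1)$, to be fixed below. Suppose that $\mu(I_0)\le\eta'$, and take $\varrho$ from Lemma~\ref{small}. Consider a subinterval $I\subset I_0$, with left endpoint $t_I$, such that
\begin{equation}\label{micro}
|I|\le\varrho,\qquad \mu(I)\log M\le\eta,
\end{equation}
and put $Y=\sup_I\iint h+\int_I\big(\int_\Sigma h+\Pi\big)$.

\emph{Step 1: the energy inequality.} Integrate \eqref{Th}. The first term and the term with $\bar c$ together give $\iiint hf_*\mathsf k+O(\iint h)$, where
\[
\mathsf k=\omega^{-p}\LL\omega^p+8(p-1)|z|,\qquad |\mathsf k|\lesssim|z|+\la v^{-2}|z|^3 .
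\]
Fix a large $K$. If $|z|>K\la w$, then $v$ lies outside the support of $\psi$ and $|z|\le2\la v$. There, \eqref{pov} gives
\[
\mathsf k\le|z|\big(64p^2(K-1)^{-2}-16p+8p\big)\le-|z| .
\]
If $|z|\le K\la w$, then $|z|+\la v^{-2}|z|^3\lesssim|z|\vartheta$, where
\[
\vartheta=1_{|z|\le1}+\la w^2\,1_{1<|z|\le K\la w}.
\]
Lemma~\ref{weight} with $\Phi(s)=s^p$ controls the boundary terms. Since $|I|\le\eta$, we obtain
\begin{equation}\label{Yp}
Y\lesssim1+\iint h(t_I)+\eta Y+X,\qquad X:=\int_I\iiint hf_*|z|\vartheta .
\end{equation}

\emph{Step 2: reduction to crossings.} The region $|z|<\delta$ contributes $O(M\delta^4|I|Y)$ to $X$. On the rest, apply Lemma~\ref{angle} to $h$, this time with $w$ fixed. The weight $\vartheta$ is constant on the spheres, and $\vartheta\le\vartheta^2$. So
\begin{equation}\label{XB}
X\lesssim\eta Y+B+(BY)^{1/2},\qquad B:=\int_I\iiint hf_*|z|\zeta\,\vartheta^21_{|z|\ge\delta}.
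\end{equation}

\emph{Step 3: counting the crossings.} Apply Lemma~\ref{bony} with $h'=f$, the radius $\varrho$, and
\[
\Psi=\Psi_\delta+\Psi^\sharp,\qquad \Psi^\sharp=z_1\Lambda^{-2}\la w^6 .
\]
By \eqref{psi1}, $|z|\zeta\vartheta^21_{|z|\ge\delta}\lesssim z_1\Psi(0,v,w)$. For $i\le2$ we have
\[
|z_1\Psi^\sharp|+\Lambda^2|\nabla_v\Psi^\sharp|\lesssim\la w^6,\qquad |D_w^i\Psi^\sharp|\lesssim\Lambda^{-1}\la w^{6-i}.
\]
With \eqref{psi1}, \eqref{psi2} and Lemma~\ref{small}, it follows that
\[
|\phi|\lesssim\eta,\qquad |\nabla\phi|\lesssim\min\big\{U_{\nu_{t,r}}+\eta\la v^{-1},\ \eta\delta^{-1}\big\},\qquad \mathcal E\lesssim\eta\varrho^{-1}Y .
\]
Lemma~\ref{hardy}, with $\lambda=\la\cdot$ and $u=\sqrt h$, and the inequality $\eps\delta^{-2}\le1$ give $\iint h(\tr A)|\nabla\phi|^2\lesssim\eta^2\Pi$. By \eqref{cost} and \eqref{micro}, the terms of Lemma~\ref{bony} that involve $\phi$ or $\mathcal E$ are all $O(\eta Y)$.

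We turn to the terms with $\phi'$. The boundary term is $O(Y\mu(I))$, because $|\phi'|\lesssim Y\la w^6$. The part of $\phi'$ coming from $\Psi^\sharp$ is $Y$ times a function of order $6$. By \eqref{order} it contributes $O(Y\mu(I))$. The part coming from $\Psi_\delta$ has gradient at most $CU_\nu$, where $\nu$ is the velocity marginal of $h(t)$ convolved with the uniform probability measure on $B_\delta$. Since $[\nu]_1\lesssim Y\log M$, its contribution is $O(Y\mu(I)\log M)$ by \eqref{sing}, together with a viscous term $O(\eps\delta^{-2}|I|Y)$. Altogether, \eqref{micro} gives $B\lesssim\eta Y$.

\emph{Step 4: iteration.} By \eqref{Yp} and \eqref{XB}, $Y\lesssim1+\iint h(t_I)+\sqrt\eta\,Y$. We now fix $\eta$, independently of $M_0$, so that the last term is absorbed. Then, for some $C_0\ge e$ independent of $M_0$,
\[
1+\sup_I\iint h\le C_0\Big(1+\iint h(t_I)\Big).
\]
Assume $\mu(I_0)\le1$. We can split $I_0$ into at most $2+\varrho^{-1}+\eta^{-1}\mu(I_0)\log M$ intervals satisfying \eqref{micro}. Also $\iint h(t_0)\lesssim M_0^{p-1}m_8(t_0)$. Therefore
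\[
\sup_{I_0}\iint h\le C(M_0)\,M^{\mu(I_0)(\log C_0)/\eta}.
\]
It suffices to take $\eta_0=\min\{\eta',\eta/\log C_0\}$.
\end{proof}

\subsection{The equation for truncations}
The next computation is linear, and we state it so that it can be reused in Section~\ref{s5}. Let $G\ge0$ with $\la v^8G$ bounded, and let $f$ solve
\begin{equation}\label{lin}
\TT f=Q(G,f)+\eps\Delta f .
\end{equation}
In this subsection $A,\bar b,\bar c$ are computed from $G$, and constants may depend on $k$.

\begin{lemma}\label{trunc}
Let $k\ge8$, $c\in\R$ and $\kappa\ge0$. Put $u=e^{-c(t-t_0)}\omega_kf$ and $h=(u-\kappa)_+^2$. Then
\[
\TT h=\dv(A\nabla h-\mathsf bh)-2|\nabla\sqrt h|_A^2+S,\qquad \mathsf b=\bar b+2A\nabla\log\omega_k,
\]
where, for suitable constants $C_k$ and $K$,
\[
S\le\big(C_k(1+\mathfrak q)-2c\big)u\sqrt h,\qquad \mathfrak q(t,r,v)=\int_{|z|\le K\la w}G(t,r,w)\la w^3\,dw .
\]
\end{lemma}
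\begin{proof}
Write $\mathsf l=\log\omega_k$. Then $\TT u=\dv(A\nabla u)-\mathsf b\cdot\nabla u+(V-c)u$, with
\[
V=\bar c+|\nabla\mathsf l|_A^2-A:D^2\mathsf l+\TT\mathsf l,\qquad \dv\mathsf b=-\bar c+2\bar b\cdot\nabla\mathsf l+2A:D^2\mathsf l .
\]
So the identity holds with $S=(\dv\mathsf b)h+2(V-c)u\sqrt h$. Up to bounded terms, $V$ and $\dv\mathsf b$ are integrals of $G(w)$ against explicit kernels. For $|z|\le K\la w$ these kernels are $O(\la w^3)$. For $|z|>K\la w$ and $K$ large we have $\mathsf l=k\log\la v$, and up to errors $O(|z|/K)$,
\[
a:D^2\mathsf l=2k|z|,\qquad b\cdot\nabla\mathsf l=-2k|z|,\qquad |\nabla\mathsf l|_a^2=0 .
\]
The two kernels are then $(8-2k)|z|$ and $-8|z|$ up to the same errors, hence negative. Finally, $h\le u\sqrt h$.
\end{proof}

Suppose that $\omega G\le M'$, with $M'\ge1$. Then $\mathfrak q\lesssim M'$, so $S\le0$ if $c$ is a large multiple of $M'$. Lemma~\ref{weight} with $\Phi(s)=(s-\kappa)_+^2$ gives the maximum principle
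\begin{equation}\label{max}
\|\omega_kf(t)\|_{L^\infty}\le e^{C_k'M'(t-t_0)}\max\big\{\|\omega_kf(t_0)\|_{L^\infty},\|\omega_kg\|_{L^\infty}\big\}.
\end{equation}

We also record a lower bound on $\bar a$. For a unit vector $e$, the quantity $|e|^2_{a(v-w)}$ is at least the cube of the distance from $w$ to the line $v+\R e$. The mass of $G$ within distance $s$ of any line is $O(M's^2)$. Therefore
\begin{equation}\label{ell}
\bar a\ge c\,\rho^{5/2}(M')^{-3/2}I,\qquad \rho=\int G\,dw .
\end{equation}

\subsection{De Giorgi iteration}
Ellipticity is needed only where the solution can grow, and there it comes from \eqref{ell}. The gain of integrability in $(t,r)$ comes from Lemma~\ref{bony}, which takes the place of an averaging lemma.

\begin{proposition}\label{sup}
There is $\eta_1>0$, independent of $M_0$, such that $\mu(I_0)\le\eta_1$ implies $M\le C(M_0)$.
\end{proposition}
\begin{proof}
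Let $\eta_1=\min\{\eta_0,1/(2C_8)\}$, where $C_8\ge1$ is the constant of Lemma~\ref{trunc}. Assume that $M$ is large in terms of $M_0$; in particular $M\ge8M_0$. Use Lemma~\ref{trunc} with $G=f$, $k=8$, $c=C_8$, and the levels $\kappa_i=\frac M2(1-2^{-i-1})$. Call the resulting functions $h_i$ and $S_i$. Then $S_i\le C_8(\mathfrak q-1)u\sqrt{h_i}$ and $\mathfrak q\lesssim M\la v^{-2}$. Consequently
\[
(S_i)_+\lesssim M^3\,1_{\{u>\kappa_i\}\cap(\mathcal G\times B_M)},\qquad \mathcal G:=\Big\{(t,r):\ t\in I_0,\ \int f\la w^3dw\ge1\Big\}.
\]
For $R\ge1$ we have $\int f\la w^3dw\lesssim R^3\rho+MR^{-2}$. Thus $\rho\gtrsim M^{-3/2}$ on $\mathcal G$, and \eqref{ell} gives $A\ge cM^{-6}I$ there.

Let $Y_i$ be the measure of $\{u>\kappa_i\}\cap(\mathcal G\times B_M)$. We have $h_i(t_0)=0$ and $\omega g\le\kappa_i$. Lemmas~\ref{weight} and \ref{trunc} therefore yield
\begin{equation}\label{Ui}
\sup_{I_0}\iint h_i+\int_{I_0}\Big(\int_\Sigma h_i+\iint\big(|\nabla\sqrt{h_i}|_A^2+|S_i|\big)\Big)\lesssim M^3Y_i .
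\end{equation}
Let $E(t,r)=\{v\in B_M:u>\kappa_{i+1}\}$ and $\mathsf e=|E|$. On $E$ we have $h_i\ge4^{-i}$. The Sobolev inequality in $v$ gives
\begin{equation}\label{e1}
\int_{\mathcal G}\mathsf e^{1/3}\lesssim4^iM^9Y_i .
\end{equation}

Next, apply Lemma~\ref{bony} with $h=h'=h_i$, $\varrho=\infty$ and $\Psi=z_1\xi(v/M)\xi(w/M)$. On $B_{2M}$ we have $|A|\lesssim M^4$ and $|\bar b|+|\mathsf b|\lesssim M^3$. Move all derivatives in the divergence term of $\TT h_i$ onto $\phi$ and $\phi'$. By \eqref{Ui}, each term on the right of Lemma~\ref{bony} is $O(M^4(M^3Y_i)^2)$. A slab of width $2s$ meets $B_M$ in measure at most $2\pi M^2s$, and so $\int_{E\times E}z_1^2\gtrsim M^{-4}\mathsf e^4$. We conclude that
\begin{equation}\label{e2}
\int_{\mathcal G}\mathsf e^4\lesssim16^iM^{14}Y_i^2 .
\end{equation}
Since $\mathsf e=(\mathsf e^{1/3})^{9/11}(\mathsf e^4)^{2/11}$, H\"older's inequality, \eqref{e1} and \eqref{e2} give
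\[
Y_{i+1}\lesssim16^iM^{10}Y_i^{1+2/11}.
\]
Hence $Y_i\to0$ as soon as $Y_0\le cM^{-55}$. Proposition~\ref{Lp} gives $Y_0\le C(M_0)M^{1-p}=C(M_0)M^{-59}$, so this holds for large $M$. By \eqref{Ui}, $u\le M/2$. Thus $\omega f\le e^{1/2}M/2<M$ on $I_0$, which contradicts the definition of $M$.
\end{proof}

Split $(0,T')$ into a bounded number of intervals of $\mu$-measure at most $\eta_1$, and apply Proposition~\ref{sup} on each in turn. We arrive at the following statement.

\begin{proposition}\label{main}
There is a constant $C_*=C_*(T)\ge\max\{e,\|\omega f_0\|_{L^\infty},\|\omega g\|_{L^\infty}\}$, independent of $\bar M$ and $\eps$, such that \eqref{stand} implies $\omega f\le C_*$.
\end{proposition}

Theorem~\ref{thm:bound} follows from Proposition~\ref{main} with $\eps=0$ and from \eqref{max} with $M'=C_*$.

\section{Global solutions}\label{s5}
\subsection{The viscous problem}
Fix $T$, and let $\bar M=2C_*(T)$ and $0<\eps\le\bar M^{-2}$.

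We first solve the linear problem \eqref{lin}, \eqref{BC} with $0\le\omega G\le\bar M$. On $\{|v|<R\}$ the coefficients are bounded and uniformly elliptic. With zero data on $\{|v|=R\}$ and prescribed bounded inflow, it has a nonnegative weak solution by J.-L.~Lions' variational theorem; see \cite{Car,Zhu1}. Starting from zero, solve it repeatedly, computing the inflow from the previous iterate by \eqref{BC}. The iterates increase. They all obey \eqref{max} with $t_0=0$, by Lemma~\ref{trunc} and the pointwise inequality in the proof of Lemma~\ref{weight}. Lemma~\ref{trunc} with $\kappa=0$ bounds $\la v^k\nabla f$ in $L^2$ for every $k$. These bounds are uniform in the iteration and in $R$, so we can pass to the limit in both and obtain a regular solution. It is unique, by Lemmas~\ref{weight} and \ref{trunc} applied to the positive part of a difference.

Now let $\mathcal C$ be the convex set of functions $G$ with $0\le\omega G\le e^{C'_8\bar MT}\bar M$. When $n=2$ we also require the axial symmetry. Map $G\in\mathcal C$ to the solution of the linear problem with coefficients computed from $\min\{G,\bar M/\omega\}$. By \eqref{max}, this maps $\mathcal C$ into itself. The image is relatively compact in $L^2$, by the bound on $\nabla f$, the decay in $v$ and velocity averaging \cite{DL}. The map is then continuous, by uniqueness. Schauder's theorem provides a fixed point $f$.

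As long as $\omega f\le\bar M$, this is a regular solution of \eqref{Leps}, and Proposition~\ref{main} improves the bound to $\bar M/2$. By \eqref{max}, the bound $\bar M$ then persists for a further time of fixed length. Hence $f$ solves \eqref{Leps} on all of $(0,T)$.

\subsection{Proof of Theorem~\ref{thm:exist}}
Choose $\eps_j\to0$ such that the construction above gives a solution $f_j$ on $(0,j)$. By Proposition~\ref{main} and \eqref{max}, the functions $\la v^kf_j$ and their traces are bounded on each fixed interval $(0,T)$, uniformly in $j\ge T$, by the constants of Theorem~\ref{thm:bound}. Along a subsequence they converge in the weak-$*$ sense, and the linear condition \eqref{BC} passes to the limit.

The distribution $(\partial_t+v_1\partial_r)f_j$ is a sum of velocity derivatives, of order at most two, of functions that are locally bounded uniformly in $j$. So the velocity averages of $f_j$ converge strongly \cite{DL}. With the uniform decay, this shows that $a*f_j$ and $b*f_j$ converge in $L^2_{\rm loc}$. The limit $f$ therefore satisfies
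\begin{equation}\label{weak}
\int_0^\infty\iint f\big(\TT\phi+\bar a:D^2\phi+2\bar b\cdot\nabla\phi\big)+\iint f_0\,\phi(0)=\int_0^\infty\Big(\int_+f\phi-\int_-f\phi\Big)
\end{equation}
for all $\phi\in C_c^\infty([0,\infty)\times[r_0,r_1]\times\R^3)$. \qed

\subsection{Proof of Corollary~\ref{cor}}
The upper bounds follow from Theorem~\ref{thm:exist}. We prove a lower bound for $f_j$ on $(0,T)$ that is uniform in $j$. The function $f_j$ is a supersolution of $\TT-A:D^2$. This operator has a comparison principle: test the equation with the positive part of a difference, and use $\dv\bar b\le0$. On $B_1$ we have $2\tr A\le C_0$, and the incoming trace of $f_j$ is at least some $\delta_0>0$. Note also that $Z\cdot\nabla$ annihilates radial functions.

Suppose that $f_j(t_i)\ge\delta_i(1-|v|^2)_+^3$ with $0<\delta_i\le\delta_0$. Comparison with $\delta_i\big(\frac14-|v|^2-C_0(t-t_i)\big)$ gives $f_j\ge\delta_i/16$ on $B_{1/4}$ up to the time $t_{i+1}=t_i+1/(8C_0)$. By \eqref{ell}, $A\ge\lambda_iI$ on this interval, for some $\lambda_i>0$ independent of $j$. With $\varphi=1-|v|^2$, we have on $B_1$
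\[
A:D^2\varphi^3\ge24\lambda_i\varphi|v|^2-3C_0\varphi^2\ge-\beta_i\varphi^3
\]
if $\beta_i$ is large. A second comparison gives $f_j(t)\ge\delta_ie^{-\beta_i(t-t_i)}(1-|v|^2)_+^3$ up to the time $t_{i+1}$. The step length is independent of $i$, so finitely many steps reach $T$.

This proves the lower bound on the density and, by \eqref{ell}, the one on $\bar a$. Lemma~\ref{trunc} with $\kappa=0$ now bounds $\la v^k\nabla f_j$ in $L^2$ uniformly in $j$, so the limit is regular. \qed

\appendix
\section{The critical Hardy inequality}\label{app}
\begin{proof}[Proof of Lemma~\ref{hardy}]
We have $\tr a=2|z|^3$, and $|\nabla u|_a^2=|z|^3|\nabla_Su|^2$, where $\nabla_S$ is the gradient along the sphere through $v$ centred at $w$. By Fubini's theorem it is enough to show that, on every sphere $S$ of radius $R$,
\[
\int_SU_\nu^2u^2\lesssim[\nu]_\lambda^2\int_S\big(|\nabla_Su|^2+(R^{-2}+\lambda^{-2})u^2\big).
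\]
By Besicovitch's theorem, $S$ is covered with bounded overlap by caps $D=S\cap B_\sigma(v_0)$, where $\sigma=\frac1{10}\min\{R,\lambda(v_0)\}$. On each cap we prove
\begin{equation}\label{cap}
\int_DU_\nu^2u^2\lesssim[\nu]_\lambda^2\int_D\big(|\nabla_Su|^2+\sigma^{-2}u^2\big).
\end{equation}
The part of $\nu$ outside $B_{2\sigma}(v_0)$ contributes at most $\sigma^{-1}\nu(\bar B_2(v))\lesssim\sigma^{-1}[\nu]_\lambda$ to $U_\nu(v)$ on $D$, which is acceptable. So we may assume that $\nu$ is carried by $B_{2\sigma}(v_0)$. We discard the restriction $|v-y|\le2$ in $U_\nu$ and rescale to $\sigma=1$. The cap is then uniformly bi-Lipschitz to the unit disc. With $L(y,y')=\log(8/|y-y'|)$, we have
\[
\int L(y,y')\,d\nu(y')\le[\nu]_\lambda\qquad\text{for }y\in B_2(v_0),
\]
where the right side refers to the original measure.

For $y,y'\in B_2(v_0)$ and $v'\in D$ we claim that
\begin{equation}\label{three}
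\int_D\frac{L(v,v')}{|v-y|\,|v-y'|}\,dS(v)\lesssim L(y,y')\big(L(v',y)+L(v',y')\big).
\end{equation}
By symmetry we may restrict to $|v-y|\le|v-y'|$. On the shell $s/2<|v-y|\le s$ we then have $|v-y'|\gtrsim s+|y-y'|$. Moreover,
\[
\int_{D\cap B_s(y)}L(v,v')\,dS(v)\lesssim s^2L(v',y).
\]
Indeed, if $|v'-y|\ge2s$ then $L(v,v')\lesssim L(v',y)$ pointwise. Otherwise the integral is $O(s^2\log(8/s))$, and $\log(8/s)\lesssim L(v',y)$. The shell therefore contributes $O\big(L(v',y)\,s/(s+|y-y'|)\big)$. Summing over dyadic $s\le4$ proves \eqref{three}.

Integrating \eqref{three} against $d\nu(y)\,d\nu(y')$ gives
\[
\sup_{v'\in D}\int_DL(v,v')\,U_\nu^2(v)\,dS(v)\lesssim[\nu]_\lambda^2 .
\]
This is a Kato-type condition, and the rest is standard. Transport $U_\nu^2$ to a function $V$ on the unit disc of $\R^2$, and extend $u$ boundedly to an element of $H_0^1$ of the disc of radius $2$. Let $\varphi$ solve $-\Delta\varphi=V$ in the larger disc, with zero boundary values. The last estimate and the maximum principle give $0\le\varphi\lesssim[\nu]_\lambda^2$. The ground state inequality then yields
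\[
\int Vu^2\le\|\varphi\|_{L^\infty}\int\frac{-\Delta\varphi}{\varphi}\,u^2\le\|\varphi\|_{L^\infty}\int|\nabla u|^2,
\]
which is \eqref{cap}.
\end{proof}

\end{document}
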